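# Super-Brownian scaling limit of critical loop-soup clusters in dimensions six and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $d\ge 6$, a large cluster of the critical Brownian loop soup on the cable graph of $\mathbb Z^d$ converges to a super-Brownian excursion, both as a measure and as a compact set. For $d\ge7$ this was conjectured by Werner. At the upper critical dimension $d=6$ the normalization has a logarithmic correction, which we compute exactly. This gives the asymptotics of the one-arm probability and of the volume tail on $\mathbb Z^6$, with explicit constants. We also extend the counting form of Lupu–Werner intensity doubling to $d=6$.

## 1. Introduction

Let $\mathcal L$ be the Brownian loop soup of intensity $1/2$ on the cable graph of $\mathbb Z^d$. Its clusters are the sign clusters of the Gaussian free field [Lu], and they form a critical percolation model. Write $\tilde{\mathcal C}(x)$ for the cluster of a vertex $x$, and $\mathcal C(x)$ for its vertex set. Let $B(x,r)$ be the closed Euclidean ball, $B_r=B(0,r)$, and $\theta(R)=P(\mathcal C(0)\not\subset B_R)$.

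### Previous results

Werner [W1] conjectured that the clusters have a scaling limit for $d=3,4,5$, and that for $d\ge7$ large clusters are described by integrated super-Brownian excursion.

* For $d=3,4,5$, Cai and Ding [CD3] constructed the scaling limit.
* For $d\ge7$, they proved $\theta(R)\asymp R^{-2}$ and $P(|\mathcal C(0)|\ge n)\asymp n^{-1/2}$ [CD1]. Lupu and Werner [LW] described the exceptional clusters that contain a macroscopic cycle: these cycles converge to a loop soup of twice the original intensity. The limit of a typical large cluster remained open.
* For $d=6$, Gao [G] proved $\theta(R)\asymp R^{-2}\sqrt{\log R}$, improving on [CD2]. This estimate was also announced by Rodriguez, Shi and Zhang [RSZ]. Gao also showed that a box contains order $\log R$ macroscopic clusters of volume order $R^4/\sqrt{\log R}$, and predicted a super-Brownian limit.

Super-Brownian limits are known for high-dimensional Bernoulli percolation [BH, CCFK]. Superprocess limits with logarithmic corrections are known for long-range percolation at its upper critical dimension [H].

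### New results

Let $G(x,y)=G(x-y)$ be the Green function of simple random walk, and put $\kappa=2/(\pi G(0))$. Then $P(0\leftrightarrow x)\sim\kappa G(x)$.

Let $Z$ be the total occupation measure of super-Brownian motion under its excursion measure $\mathbb N_x$. Given its mass, $Z$ is a rescaled integrated super-Brownian excursion. We normalize it so that, for $\psi\in C_c^+(\mathbb R^d)$, the function $u_\psi(x)=\mathbb N_x[1-e^{-Z(\psi)}]$ solves
$$u+\tfrac12\mathsf G(u^2)=\mathsf G\psi,\qquad \mathsf G=(-\tfrac1{2d}\Delta)^{-1}.\tag{1}$$
It is classical [I, LG] that
$$u_\psi\le\sqrt{2\|\psi\|_\infty},\qquad \mathbb N_0(Z(1)\ge t)=\sqrt{2/(\pi t)},\qquad \mathbb N_0(Z(B_r^c)>0)=w_d(0)r^{-2}.\tag{2}$$
Here $w_d$ is the unique positive solution of $\Delta w=dw^2$ in the unit ball that blows up at the boundary. Direct differentiation gives $w_6(x)=4(1-|x|^2)^{-2}$.

For $d\ge7$, let $a_R=a(d)\in(0,\infty)$ be the constant defined in Section 3. For $d=6$, let
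$$a_R=\frac{6\sqrt3}{\pi^2}\sqrt{\frac{\log R}{G(0)}}.$$
In both cases, set
$$Z_R=\frac{a_R}{\kappa R^4}\sum_{x\in\mathcal C(0)}\delta_{x/R}.$$

**Theorem 1 (scaling limit).** Let $d\ge6$ and $R\to\infty$.

1. For every bounded continuous $\psi\ge0$,
$$R^2a_R^{-1}E[1-e^{-Z_R(\psi)}]\to\mathbb N_0[1-e^{-Z(\psi)}].$$
2. Conditionally on $\mathcal C(0)\not\subset B_R$, the pair $(Z_R,\mathcal C(0)/R)$ converges in law to $(Z,\operatorname{supp}Z)$ under $\mathbb N_0(\,\cdot\mid Z(B_1^c)>0)$, for the weak and Hausdorff topologies. The same holds with the conditionings $Z_R(1)\ge1$ and $Z(1)\ge1$.

**Theorem 2 (exact asymptotics).** For $d\ge6$,
$$\theta(R)\sim \frac{w_d(0)\,a_R}{R^{2}},\qquad P(|\mathcal C(0)|\ge n)\sim\sqrt{\frac{2\kappa\, a_{n^{1/4}}}{\pi n}}.$$
In particular, on $\mathbb Z^6$,
$$\theta(R)\sim\frac{24\sqrt3}{\pi^2\sqrt{G(0)}}\,\frac{\sqrt{\log R}}{R^2},\qquad P(|\mathcal C(0)|\ge n)\sim\frac{2\cdot3^{3/4}}{\pi^2G(0)^{3/4}}\,\frac{(\log n)^{1/4}}{\sqrt n}.$$

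Together with [CD3], Theorem 1 gives a scaling limit for this model in every dimension $d\ge3$.

For the last result, fix $\varepsilon\in(0,1)$ and consider the loop soup in $\{|x|<R,\ x_1^2+x_2^2>\varepsilon^2R^2\}$. Call a closed path *odd* if it winds an odd number of times around $\{x_1=x_2=0\}$. The number $N_R$ of odd loops is Poisson, with bounded mean $\lambda_R$. Let $M_R$ be the number of clusters containing an odd cycle.

**Theorem 3 (intensity doubling in dimension six).** For $d=6$, the total variation distance between $(N_R,M_R-N_R)$ and a pair of independent Poisson$(\lambda_R)$ variables tends to zero.

This is the counting form of doubling. Unlike [LW], we do not describe the shapes of the additional cycles.

### Method

Dynkin's isomorphism represents a cluster, seen from one of its points, as a Brownian path together with the independent clusters it hits. We use this to show that the equilibrium measure of a cluster of radius $R$ is close to $1/a_R$ times its counting measure.

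In dimension six, $a_R$ is asymptotic to the mean potential $A(R)$ of the cluster at a typical point. A variance bound shows that this potential concentrates, and yields the relation $A(R)(A(2R)-A(R))\to\text{constant}$. We then add a ghost field, as in [AB]. The marked clusters act on Brownian motion like a deterministic killing potential, and this produces (1).

The last-exit and self-consistency arguments are inspired by Lawler's work in four dimensions [La]. The use of typical potentials follows work on random-walk capacities such as [BW]. The corrector in Section 5 is in the spirit of [CM]. The bound on $\epsilon$ in Step 3 of Section 4 is essentially Gao's weighted escape estimate, which he also uses through Dynkin's isomorphism. We derive it from our variance bound and use no result of [G].

## 2. Preliminaries

Edges are identified with unit segments. In lattice formulas, $x,y,z,w$ denote vertices and $b$ denotes a cable point. We write
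$$\langle x\rangle=|x|\vee1,\qquad \psi_R=\psi(\cdot/R),\qquad f(F)=\sum_{x\in F}f(x),\qquad \mathcal C(F)=\bigcup_{x\in F}\mathcal C(x).$$
Sums over $\mathcal C$ run over the clusters that contain a vertex.

Let $X$ be Brownian motion on the cable graph, with law $\mathbf P_b$ and hitting times $T_F$. Functions of $X_T$ are set to zero when $T=\infty$. Local times are normalized by $\mathbf E_xL^y_\infty=G(x,y)$. The *skeleton* of $X$ is a simple random walk $S$. The local times spent at its successive steps, called *holding times*, are i.i.d. $\mathrm{Exp}(1)$ and independent of $S$.

The cable Green function satisfies $G(b,b')\asymp\langle b-b'\rangle^{2-d}$. It is given by linear interpolation unless $b,b'$ lie inside the same edge. We use the gradient bound $|G(x)-G(x')|\lesssim\langle x\rangle^{1-d}$ for neighbours $x,x'$ [LL], and the inequality
$$G(x,w)G(w,y)\lesssim G(x,y)\,[G(x,w)+G(w,y)].\tag{3}$$

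For a vertex set $F$, put $\mathrm{hm}_F(x,z)=\mathbf P_x(X_{T_F}=z)\le G(x,z)$. Let $T\le T_F$ be a stopping time at which $X$ lies on a closed edge with an endpoint in $F$. With conditional probability at least $1/(2d)$, $X_{T_F}$ is an endpoint of that edge. Hence, for $\phi\ge0$,
$$\mathbf E_x\phi(X_T)\le2d\sum_{z\in F}\mathrm{hm}_F(x,z)\sup_{B(z,1)}\phi.\tag{4}$$

### Known facts

A subscript $D$ refers to the soup, field or Green function in an open subset $D$ of the cable graph.

**(F1) Coupling [Lu].** The occupation field of the soup is $\ell=\varphi^2/2$, where $\varphi$ is the free field. The clusters are the components of $\{\ell>0\}$. They are bounded, and given $\ell$ the signs of $\varphi$ on them are independent and uniform. Consequently
$$P_D(x\leftrightarrow y)=\frac2\pi\arcsin\frac{G_D(x,y)}{\sqrt{G_D(x,x)G_D(y,y)}},\qquad E_D[|\varphi_y|;x\leftrightarrow y]=\sqrt{\frac2\pi}\frac{G_D(x,y)}{\sqrt{G_D(x,x)}}.$$

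**(F2) Markov property** (see [W1]). Given the clusters of a finite vertex set, the remaining loops form a soup in the complement of their closures. In particular, they are dominated by an independent copy of $\mathcal L$.

**(F3) Dynkin's isomorphism** ([MR, Ch. 8], combined with (F1)). Define the path measure $\mu^D_{xy}$, of mass $G_D(x,y)$, by
$$\int f\,d\mu^D_{xy}=\mathbf E_x\int_0^{T_{D^c}}f(X[0,t])\,dL^y_t.$$
Let $\ell^\gamma$ be the local time field of a path $\gamma$. For $F\ge0$,
$$E_D[|\varphi_x\varphi_y|F(\ell);x\leftrightarrow y]=\int\mu^D_{xy}(d\gamma)\,E_DF(\ell+\ell^\gamma).$$

**(F4) A crude arm bound [DW].** For $d\ge6$, $\theta(r)\lesssim r^{-1/2}$.

### Spine measures

Under $\mathbb P_{xy}$, let $\gamma$ have law $\mu_{xy}/G(x,y)$ and be independent of $\mathcal L$. Under $\mathbb P_\infty$, let $\gamma$ instead be an infinite Brownian path from $0$.

The *spine cluster* is the component of the starting point in $\{\ell+\ell^\gamma>0\}$. Local time is positive on the interior of the range of $\gamma$. So the vertex set of the spine cluster is
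$$\mathcal I=\{z:\tilde{\mathcal C}(z)\cap\gamma\ne\emptyset\}.$$
Under these measures, functionals of the cluster of the starting point are evaluated on the spine cluster. With $\omega_x=(2\ell_x+2\ell_x^\gamma)^{-1/2}$, (F3) reads
$$E[F;x\leftrightarrow y]=G(x,y)\,\mathbb E_{xy}[\omega_x\omega_yF].\tag{5}$$

For $x\ne y$, the first and last holding times $\xi,\xi'$ of $\gamma$ are independent exponentials, independent of its skeleton. We have $\omega_x\le(\varphi_x^2+2\xi)^{-1/2}$, and likewise at $y$. The density of $(\varphi_x,\varphi_y)$ is uniformly bounded by a multiple of a product Gaussian density. Therefore
$$\omega_x\text{ and }\omega_x\omega_y\text{ are bounded in }L^{5/2}(\mathbb P_{xy}),\text{ uniformly in }x\ne y.\tag{6}$$
Likewise $\omega_0\in L^{5/2}(\mathbb P_\infty)$.

Let $\bar\gamma$ consist of the vertices of $\gamma$ and their neighbours. Then $\mathcal I\subset\mathcal C(\bar\gamma)$ and $\omega_x\omega_y\le(4\xi\xi')^{-1/2}$. Thus, for increasing $F\ge0$,
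$$E[F(\mathcal C(x));x\leftrightarrow y]\lesssim\int\mu_{xy}(d\gamma)\,EF(\mathcal C(\bar\gamma)).\tag{7}$$
This is also trivially true for $x=y$. In particular, we get the tree bound
$$P(x\leftrightarrow y\leftrightarrow z)\lesssim\sum_wG(x,w)G(y,w)G(z,w).\tag{8}$$

The *$s$-picture* at $x$ consists of $\omega_x$ and the part of the spine cluster in $B(x,s)$, translated to the origin. Put $K=8d+40$.

**Lemma 4.** If $|x-y|\ge s^K$, the $s$-pictures at $x$ and $y$ under $\mathbb P_{xy}$ are within total variation $O(s^{-5})$ of two independent $s$-pictures under $\mathbb P_\infty$. Consequently, let $f_1(x)$ and $f_2(y)$ be translation-covariant functions of $\tilde{\mathcal C}(x)\cap B(x,s)$ and $\tilde{\mathcal C}(y)\cap B(y,s)$, bounded by one. Then
$$\frac{E[f_1(x)f_2(y);x\leftrightarrow y]}{G(x,y)}=\mathbb E_\infty[\omega_0f_1]\,\mathbb E_\infty[\omega_0f_2]+O(s^{-3}).\tag{9}$$

*Proof.* We may assume $s$ is large. Let $t=s^{2d+10}$ and $r=t^2$. By (F4), except with probability $O(s^{-5})$, all clusters of $\mathcal L$ meeting $B(x,s)$ stay in $B(x,t)$, and similarly at $y$.

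Cut $\gamma$ at its first vertex outside $B(x,r)$ and its last vertex outside $B(y,r)$, called $x'$ and $y'$. By the Markov property and reversibility, the two end pieces have density
$$G(x',y')/G(x,y)=1+O(1/r)$$
with respect to independent stopped Brownian motions. The middle piece has conditional law $\mu_{x'y'}/G(x',y')$. It meets $B(x,t)\cup B(y,t)$ with probability $O((t/r)^{d-2})$.

Outside these events, the pictures equal those formed by the end pieces and the loops contained in the disjoint balls $B(x,r)$ and $B(y,r)$. The same localization works under $\mathbb P_\infty$. This proves the first assertion. Then (9) follows from (5), (6) and Hölder's inequality. ∎

## 3. Equilibrium measure and counting measure

Let $T_y$ be the hitting time of $\tilde{\mathcal C}(y)$, and put
$$q(y)=E\,\mathbf P_0(T_y<\infty)=\mathbb P_\infty(y\in\mathcal I).$$
Fix a Lipschitz function $\chi$ on $[0,\infty)$ with $1_{[0,1]}\le\chi\le1_{[0,2]}$. For $\delta\in(0,1)$, set
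$$G^<(b,b')=G(b,b')\,\chi\Big(\frac{|b-b'|}{\delta R}\Big),\qquad G^>=G-G^<.$$
For $d=6$, let $\nu_{\mathcal C}=a_R^{-1}\sum_{z\in\mathcal C}\delta_z$. For $d\ge7$, let $\nu_{\mathcal C}$ be the equilibrium measure of the closure of $\tilde{\mathcal C}$, so that $G\nu_{\mathcal C}=1$ on that set.

**Proposition 5.** Let $d\ge6$, and fix $\psi\in C_c^+$ and $\delta$. As $R\to\infty$, uniformly in $x$:

(a) $\nu_{\mathcal C}(B(x,1))\lesssim1/a_R$;

(b) $E\sum_{\mathcal C}\big(\nu_{\mathcal C}(\psi_R)-\psi_R(\mathcal C)/a_R\big)^2=o(R^{d+2}/a_R^2)$;

(c) $\sum_y\psi_R(y)\,E\,\mathbf E_x\big[|G^<\nu_{\mathcal C(y)}(X_{T_y})-1|;T_y<\infty\big]=o(R^4/a_R)$;

(d) $\sum_y\psi_R(y)\,q(y-x)\lesssim R^4/a_R$.

*Proof for $d\ge7$.* Part (a) follows from $G\nu_{\mathcal C}\le1$. Part (d) follows from $q\lesssim G*G$, a consequence of (4).

Put $J_r(z)=\sum_{w\in\mathcal C(z),\,|w-z|\ge r}G(z,w)$. By (8) and (3),
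$$E[J_r(z);z\leftrightarrow y]\lesssim\sum_wG(z,w)G(w,y)(r+|w-z|)^{4-d}\lesssim r^{6-d}G(z,y).\tag{10}$$
At a point $b$ of the closed cluster within distance one of $z\in\mathcal C$, we have $|1-G^<\nu_{\mathcal C}(b)|\lesssim J_{\delta R/2}(z)$. By (4) and (10), the sum in (c) is $O(R^4(\delta R)^{6-d})$.

For (b), share the $\nu_{\mathcal C}$-mass of each edge equally among its endpoints in $\mathcal C$. Let $e(z)$ be the mass that $z$ receives. Define $e_s(z)$ in the same way from the equilibrium measure of the closure of $\tilde{\mathcal C}(z)\cap B(z,s)$, for $s\ge2$.

The equilibrium measure of a subset is obtained by running Brownian motion from that of the larger set until it hits the subset. Hence $e_s$ is bounded, decreases in $s$, and satisfies $0\le e_s(z)-e(z)\lesssim J_{s-1}(z)$. Define
$$g=\lim_{s\to\infty}\frac{\mathbb E_\infty[\omega_0e_s(0)]}{\mathbb E_\infty[\omega_0]}.$$
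By (9) and (10), as $|z-y|\to\infty$,
$$E[e(z)-g;z\leftrightarrow y]=o(G(z,y)),\qquad E[(e(z)-g)(e(y)-g);z\leftrightarrow y]=o(G(z,y)).$$
Sum the second estimate against $\psi_R(z)\psi_R(y)$. Since $\psi$ is uniformly continuous and $E\sum_{\mathcal C}|\mathcal C\cap B_{CR}|^2\lesssim R^{d+2}$, this gives (b) with $a(d):=1/g$.

It remains to check that $g>0$. We have
$$1=G\nu_{\mathcal C(0)}(0)\lesssim\sum_{z\in\mathcal C(0)\cap B_r}e(z)+J_r(0).$$
Integrate over $\{0\leftrightarrow y\}$, divide by $G(y)$, and let $y\to\infty$. This gives $\kappa\lesssim r^dg+r^{6-d}$ for all $r$, so $g>0$. ∎

## 4. Proof of Proposition 5 in dimension six

Parts (a) and (b) are trivial here. For $r\le\infty$, define
$$U_r(z)=\sum_{w\in\mathcal C(z)\cap B(z,r)}G(z,w),\qquad \mathrm{Es}_r(z)=\mathbf P_z\big(S_n\notin\mathcal C(z)\cap B(z,r)\ \ \forall n\ge1\big).$$
We omit $z$ when $z=0$. Set
$$A(r)=\mathbb E_\infty U_r=\sum_{|x|\le r}G(x)q(x),\qquad\epsilon(r)=\mathbb E_\infty[\omega_0\mathrm{Es}_r].$$
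The function $\epsilon$ is bounded and nonincreasing. We regularize it by setting
$$\eta_0(r)=\epsilon(r^{1/K})+r^{-1/K},\qquad\eta(r)=\sup_{0<t\le1}t^{1/10}\eta_0(tr\vee1),\qquad V(R)=\sum_{1\le2^k\le R}\eta(2^k)^2.$$
Then $\eta$ is bounded and nonincreasing, and
$$\eta(r')\le(1+r/r')^{1/10}\eta(r)\qquad(r,r'\ge1).\tag{11}$$
Write $\eta(x)=\eta(\langle x\rangle)$ and $k_R(x)=\langle x\rangle^{-2}\wedge R^2\langle x\rangle^{-4}$. We often use the elementary bound
$$\sum_zG(z)G(z,x)\Big(1+\frac{\langle x\rangle}{\langle z\rangle\wedge\langle x-z\rangle}\Big)^{1/2}\lesssim\langle x\rangle^{-2}.\tag{12}$$

### Step 1. Hitting estimates

For $|x-z|\ge4s$, the standard harmonic measure estimate [LL, §6.5] gives
$$\mathrm{hm}_{\mathcal C(z)}(x,z)\le\mathrm{hm}_{\mathcal C(z)\cap B(z,s)}(x,z)\lesssim G(x,z)\,\mathrm{Es}_s(z).$$
Put $m=\langle x-z\rangle\wedge\langle z-w\rangle$ and $m'=m\wedge\langle w-y\rangle$. Applying (9) with $s^K=m$ and $s^K=m'$ gives
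$$E[\mathrm{hm}_{\mathcal C(z)}(x,z);z\leftrightarrow w]\lesssim G(x,z)G(z,w)\,\eta(m),\tag{13}$$
$$E[\mathrm{hm}_{\mathcal C(z)}(x,z)\,\mathrm{hm}_{\mathcal C(z)}(y,w);z\leftrightarrow w]\lesssim G(x,z)G(z,w)G(w,y)\,\eta(m')^2.\tag{14}$$
For bounded $m$ or $m'$ these are trivial. From (4) and (11)–(13),
$$q(x)\lesssim\langle x\rangle^{-2}\eta(x),\qquad A(2r)-A(r)\lesssim\eta(r).\tag{15}$$

### Step 2. The variance bound

We claim that
$$\operatorname{Var}_{\mathbb P_\infty}(U_R)\lesssim V(R).\tag{16}$$
Let $f=G(\cdot)1_{B_R}$. Write
$$\mathbb E_\infty U_R^2=\sum_{x,y}f(x)f(y)\,\mathbb P_\infty(x,y\in\mathcal I)=Q_1+Q_2,$$
according to whether or not $x$ and $y$ lie in the same cluster of $\mathcal L$.

*One cluster.* Apply (4), and then (7) to the increasing function $\mathcal C\mapsto\mathbf P_0(T_{\mathcal C}<\infty)$. A union bound gives
$$Q_1\lesssim\sum_{x,y}f(x)f(y)\,E\sum_{\mathcal C}\mathbf P_0(T_{\mathcal C}<\infty)\,\mu_{xy}(\bar\gamma\cap\mathcal C\ne\emptyset).$$
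By the Markov property and (4), the last factor is at most $C\sum_w\mathrm{hm}_{\mathcal C}(x,w)G(w,y)$. Since $Gf\lesssim k_R$, (14) yields
$$Q_1\lesssim\sum_{x,z,w}G(z)G(z,w)G(w,x)f(x)k_R(w)\,\eta\big(\langle z\rangle\wedge\langle z-w\rangle\wedge\langle w-x\rangle\big)^2.$$
Use (11) to extract the factor $\eta(w)^2$. The sum over $z$ is then $O(\langle w\rangle^{-2})$, and the sum over $x$ is $O(k_R(w))$. Hence
$$Q_1\lesssim\sum_w\langle w\rangle^{-2}k_R(w)^2\eta(w)^2\lesssim V(R).$$

*Two clusters.* By (F2), applied conditionally on $\gamma$, we get an upper bound by taking the two clusters independent. Apply the strong Markov property when $\gamma$ first hits one of them:
$$Q_2\le2\sum_xf(x)\,E\,\mathbf E_0\Phi(X_{T_x}),\qquad\Phi(b)=\sum_yf(y)\,E\,\mathbf P_b(T_y<\infty).$$

At a vertex, $\Phi(z)=\sum_yf(y+z)q(y)$. By (15) and (11), the terms with $|y|\le2\langle z\rangle$ contribute $O(\eta(z))$. For the other terms,
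$$f(y+z)\le1_{|y|\le2R}\big(G(y)+C\langle z\rangle|y|^{-5}\big).$$
Therefore
$$\Phi(z)\le\big(A(2R)-A(2\langle z\rangle)\big)_++C\eta(z).$$

Inside an edge, $\mathbf P_b(T_y<\infty)$ is linear in $b$ unless $\mathcal C(y)$ contains an endpoint. That exception adds only $O(\langle b\rangle^{-2})=O(\eta(b))$ to $\Phi(b)$. Using (15) and (11) again, we obtain, for all $b$ and all $|x|\le R$,
$$\Phi(b)\le A(2R)-A(|x|)+C\eta(x)\big(1+\langle x\rangle/\langle b\rangle\big)^{1/10}.$$
Estimate the last term with (4), (13) and (12):
$$Q_2\le2\sum_xf(x)q(x)\big(A(2R)-A(|x|)\big)+C\sum_xf(x)\langle x\rangle^{-2}\eta(x)^2.$$
The second sum is $O(V(R))$. For the first, expanding the square $A(R)^2$ shows that
$$2\sum_xf(x)q(x)\big(A(R)-A(|x|)\big)\le A(R)^2.$$
Finally, $A(R)(A(2R)-A(R))\lesssim\eta(R)\sum_{2^k\le R}\eta(2^k)\le V(R)$. This proves (16).

### Step 3. Decay of the escape probability

We prove two inequalities linking $A$ and $\epsilon$.

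*First inequality.* The last-exit decomposition for the set $\mathcal C(0)\cap B_R$ gives
$$\sum_{z\in\mathcal C(0)\cap B_R}G(z)\,\mathrm{Es}_{2R}(z)\le1.$$
Multiply by $|\varphi_y|1_{0\leftrightarrow y}/G(y)$ and take expectations. Apply (F3) to the pair $z,y$ in each term, and let $y\to\infty$. Lemma 4 and translation invariance give $\mathbb E_\infty[\omega_0\mathrm{Es}_{2R}U_R]\lesssim1$. Split according to whether $U_R\ge A(R)/2$. By (6), (16) and the inequalities of Hölder and Chebyshev,
$$\epsilon(2R)\lesssim\frac1{A(R)}+\Big(\frac{V(R)}{A(R)^2}\Big)^{3/5}.\tag{17}$$

*Second inequality.* Let $\varrho(y)=E[\mathrm{Es}_\infty;0\leftrightarrow y]$. The last-exit decomposition gives $q\ge G*\varrho$, so
$$A(R)\gtrsim\sum_{|y|\le R}\langle y\rangle^{-2}\varrho(y).$$
Moreover, $\varrho(y)\gtrsim E[|\varphi_y|\mathrm{Es}_\infty;0\leftrightarrow y]$. To see this, condition on the first $n$ positions $S_1,\dots,S_n$ of the escaping walk and on their clusters. Compare the two formulas of (F1) in the complementary domain, and let $n\to\infty$.

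Now apply (F3). Keep only the paths $X[0,t]$ with $t<\tau$, where $\tau$ is the first visit to a vertex outside $B_R$. Let $\Omega$ be the event that no cluster meeting $B_{R+1}$ leaves $B_{R^{14}}$. By (F4), $P(\Omega^c)\lesssim1/R$. On $\Omega$, the value of $\omega_0\mathrm{Es}_\infty$ for $X[0,t]$ is at least the value of $\omega_0\mathrm{Es}_{R^{14}}$ for the infinite path. Hence
$$A(R)\gtrsim\mathbb E_\infty\Big[\omega_0\mathrm{Es}_{R^{14}}\sum_y\langle y\rangle^{-2}L^y_\tau;\ \Omega\Big].$$
Between the exits from $B_{2^k}$ and $B_{2^{k+1}}$, the last sum gains at least $c$ with conditional probability at least $1/2$. It therefore exceeds $c'\log R$ except with probability $O(R^{-c'})$. By Hölder's inequality,
$$A(R)\gtrsim\big(\epsilon(R^{14})-CR^{-c}\big)\log R.\tag{18}$$

*Bootstrap.* Suppose $\epsilon(r)\lesssim(\log r)^{-\alpha}$ for some $\alpha\in[0,1/2)$. This holds for $\alpha=0$. Put $n=\log R$ and $t=\epsilon(R^{14})$. Then $V(R)\lesssim n^{1-2\alpha}$. If $t\ge n^{-1/2}$, (17) and (18) give
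$$t\lesssim\frac1{nt}+\big(n^{-1-2\alpha}t^{-2}\big)^{3/5}.$$
So we may replace $\alpha$ by $\min\{1/2,\ 3(1+2\alpha)/11\}$. The successive values are $0$, $3/11$, $51/121$ and $1/2$. We conclude that
$$\epsilon(r)+\eta(r)\lesssim(\log r)^{-1/2},\qquad V(R)\lesssim\log\log R.\tag{19}$$
Together with (15), this proves (d).

### Step 4. Concentration for a finite spine

In this step, norms are taken in $L^2(\mathbb P_{0y})$, with $y\ne0$. For $1\le\rho<\infty$, put $\lambda(x)=1+\log_+(\rho/\langle x\rangle)$. We claim that
$$\|U_\rho-A(\rho)\|\lesssim V(\rho)^{1/2}+\lambda(y),\qquad\text{and}\qquad\|U_\infty-U_\rho\|\lesssim1\ \text{ if }\rho\ge2|y|.\tag{20}$$

By (F2) and (8), for a vertex set $F$ and a function $f\ge0$,
$$E[f(\mathcal C(F))^2]\lesssim\Big(\sum_FGf\Big)^2+\sum_FG\big((Gf)^2\big).$$
For $f=G(\cdot)1_{B_\rho}$, both $Gf$ and $G((Gf)^2)$ are $O(k)$ with $k=k_\rho$. For $f=G(\cdot)1_{B_\rho^c}$, the same holds with $k=(\rho+|\cdot|)^{-2}$. So, given a piece of path, the clusters it hits make a contribution with second moment $O(1+W^2)$, where $W=\sum_nk(S_n)$ is summed along that piece.

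For the first claim, cut the spine at its first vertex $x$ outside $B_{|y|/2}$. We have $Gk_\rho\lesssim\lambda$ and $G(k_\rho\lambda)\lesssim\lambda^2$. By the Markov property and (3), the remaining piece satisfies
$$\mathbb EW^2\lesssim(\lambda(x)+\lambda(y))^2\lesssim\lambda(y)^2$$
under both $\mathbb P_{0y}$ and $\mathbb P_\infty$. Deleting it thus changes $U_\rho$ by $O(\lambda(y))$ in $L^2$ under either law. The law of the initial piece under $\mathbb P_{0y}$ has bounded density $G(x,y)/G(y)$ with respect to its law under $\mathbb P_\infty$. Now apply (16).

For the second claim, use the whole spine and the second choice of $k$:
$$G(y)\,\mathbb E_{0y}W^2\lesssim\rho^{-2}\sum_{w,w'}\langle w\rangle^{-5}\langle w-w'\rangle^{-4}\langle w'-y\rangle^{-5}\lesssim\rho^{-2}|y|^{-2}.$$
This proves (20).

Let $Y(z)=\sum_{w\in\mathcal C(z)}\langle w-z\rangle^{-5}$. Since $Y\lesssim\sum_{j\ge0}2^{-j}U_{2^j}$, (20) gives $\|Y\|\lesssim1$. For $z\in\mathcal C$ and $|b-z|\le1$, the gradient bound gives
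$$U_{\delta R-1}(z)-CY(z)\le G^<1_{\mathcal C}(b)\le G1_{\mathcal C}(b)\le U_\infty(z)+CY(z).$$
Thus both middle terms are within $\Delta(z)$ of $A(R)$, where
$$\Delta(z)=|U_{\delta R-1}(z)-A(R)|+|U_\infty(z)-A(R)|+CY(z).$$
Apply (20) with $\rho=\delta R-1$ and with $\rho=R\vee2|y|$. By (15) and (19),
$$\|\Delta\|\lesssim_\delta(\log\log R)^{1/2}\Lambda(y),\qquad\Lambda(y)=1+\big|\log(\langle y\rangle/R)\big|.\tag{21}$$

### Step 5. The asymptotics of $A$

Let $t=(\log R)^{1/4}$. By (5), (6) and (21), uniformly in $z\ne y$,
$$E[\Delta(z)1_{\Delta(z)>t};z\leftrightarrow y]\lesssim G(z,y)\big(t^{-1/3}\mathbb E_{zy}\Delta(z)^2\big)^{3/5}=o(1)\,G(z,y)\Lambda(y-z)^2.$$
Let $G^*$ denote either $G$ or $G^<$. We split according to whether the deviation exceeds $t$, and use (4) for the large deviations. For fixed $M$, uniformly in $x$,
$$\begin{aligned}&\sum_{|y|\le MR}E\,\mathbf E_x\big[|G^*1_{\mathcal C(y)}(X_{T_y})-A(R)|;T_y<\infty\big]\\&\qquad\lesssim tR^4\eta(R)+o(1)\sum_{|y|\le MR}\sum_zG(x,z)G(z,y)\Lambda(y-z)^2+R^2\log R\\&\qquad=o(R^4).\end{aligned}\tag{22}$$
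Here the double sum is $O(R^4)$. The term $R^2\log R$ accounts for $z=y$, since $E\Delta(z)\lesssim\log R$.

The strong Markov property gives $G1_{\mathcal C(y)}(0)=\mathbf E_0[G1_{\mathcal C(y)}(X_{T_y})]$. Multiply by $G(y)$, take expectations, and sum over $R<|y|\le2R$. By (22),
$$A(R)\big(A(2R)-A(R)\big)=\sum_{R<|y|\le2R}G(y)\sum_zG(z)P(z\leftrightarrow y)+o(1).$$
In dimension six,
$$G(y)\sim3\pi^{-3}|y|^{-4},\qquad G*G(y)\sim9\pi^{-3}|y|^{-2},$$
the second because $-\frac1{12}\Delta|y|^{-2}=\frac13|y|^{-4}$. The unit sphere has area $\pi^3$. So the right side tends to $27\kappa\pi^{-3}\log2$.

Since $A(2R)-A(R)\to0$, it follows that $A(2R)^2-A(R)^2\to54\kappa\pi^{-3}\log2$. Summing over dyadic scales and using monotonicity,
$$A(R)\sim(54\kappa\pi^{-3}\log R)^{1/2}=a_R.$$
Part (c) now follows from (22) with $G^*=G^<$, together with (d). ∎

## 5. The limiting equation

From now on $d\ge6$. Fix $\psi\in C_c^+$ and $s\ge0$, and put $h=a_R\psi_R/(\kappa R^4)$. Mark each vertex $y$ independently with probability $1-e^{-sh(y)}$. Let $\mathcal K$ be the union of the closures of the clusters that contain a mark, and let $D$ be its complement. Define
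$$p_s(x)=P(x\in\mathcal K)=E[1-e^{-sh(\mathcal C(x))}],\qquad u_s=R^2p_s/a_R.$$
By (F1), $u_s\lesssim s\zeta$, where $\zeta(x)=(1+|x|/R)^{2-d}$. In particular $\|p_s\|_\infty\to0$.

Differentiate in $s$ and use (F2) and (F1):
$$\partial_su_s(x)=\frac1{\kappa R^2}\sum_y\psi_R(y)\,E[P_D(x\leftrightarrow y)]\ \ge\ R^{-2}E[G_D\psi_R(x)].\tag{23}$$
The two sides of this inequality differ by $o(1)$, uniformly in $x$. Indeed, $P_D(x\leftrightarrow y)-\kappa G_D(x,y)$ is always $O(G(x,y))$. It is at most $\varepsilon_MG(x,y)$, with $\varepsilon_M\to0$, when $|x-y|\ge M$ and $\mathcal K$ avoids $B(x,M)\cup B(y,M)$. For fixed $M$, this avoidance has probability tending to one.

Let $\bar\nu$ be the measure with mass $p_s(x)/a_R=u_s(x)/R^2$ at each vertex $x$. The Feynman–Kac formula provides a solution of
$$v+G(v\bar\nu)=R^{-2}G\psi_R,\qquad0\le v\lesssim\zeta.\tag{24}$$
Extend $v$ linearly along edges. By the gradient bound, $v$ is $O(1/R)$-Lipschitz.

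**Lemma 6.** $R^{-2}E[G_D\psi_R(x)]-v(x)\to0$ uniformly in $x$.

*Proof.* Let $\nu$ be the sum of $\nu_{\mathcal C}$ over the marked clusters. Set
$$\tilde v=R^{-2}G\psi_R-G(v\nu)=v+G\big(v(\bar\nu-\nu)\big).$$
Since $\nu$ is supported on $\mathcal K$, the strong Markov property gives
$$R^{-2}G_D\psi_R(x)=\tilde v(x)-\mathbf E_x\tilde v(X_{T_{\mathcal K}}).\tag{25}$$
By Proposition 5(a),
$$E(\nu+\bar\nu)(B(w,1))\lesssim R^{-2}\zeta(w).\tag{26}$$

*Law of large numbers.* Let $\phi\in C_c^+$. By Proposition 5(b) and Cauchy–Schwarz,
$$E\Big|\nu(\phi_R)-a_R^{-1}\sum_{z\in\mathcal K}\phi_R(z)\Big|\le o\big(R^{(d+2)/2}/a_R\big)\Big(E\sum_{\mathcal C}h(\mathcal C)^2\Big)^{1/2}=o(R^{d-2}).$$
By (F2), $P(z,w\in\mathcal K,\ z\not\leftrightarrow w)\le p_s(z)p_s(w)$. So (8) gives
$$\operatorname{Var}\sum_{z\in\mathcal K}\phi_R(z)\le s\sum_{z,w,y}\phi_R(z)\phi_R(w)h(y)P(z\leftrightarrow w\leftrightarrow y)\lesssim a_RR^{d+2}.$$
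Since $R^{6-d}/a_R\to0$, we obtain $E|(\nu-\bar\nu)(\phi_R)|=o(R^{d-2})$.

*Far field.* Put $\Xi=\sup_b|G^>(v(\bar\nu-\nu))(b)|$. The functions $R^{d-2}G^>(b,\cdot)v(\cdot)$ are bounded by $C_\delta\zeta$ and are $C_\delta/R$-Lipschitz. By (26), the region outside $B_{MR}$ contributes $O_\delta(M^{4-d})$ to $E\Xi$. On $B_{MR}$, these functions can be approximated uniformly, to any given accuracy, by bounded linear combinations of finitely many functions $\phi_R$. The law of large numbers thus gives $E\Xi\to0$ for each fixed $\delta$.

*Near field.* By (26), $E\,G^<(\nu+\bar\nu)(b)\lesssim\delta^2$ for every $b$. Hence
$$E|\tilde v(x)-v(x)|\lesssim\delta^2+o(1).$$

*Boundary values.* Let $b$ lie in the closure of a marked cluster $\tilde{\mathcal C}$. Since $v$ varies by $O(\delta)$ on $B(b,2\delta R)$,
$$|\tilde v(b)|\lesssim|G^<\nu_{\mathcal C}(b)-1|+G^<(\nu-\nu_{\mathcal C})(b)+\delta+\Xi.$$
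If $T_{\mathcal K}$ is finite, it equals $T_y$ for some marked vertex $y$. Let $\nu^{(y)}$ be the part of $\nu$ coming from clusters other than $\mathcal C(y)$. It does not depend on the mark at $y$. A union bound gives
$$E\,\mathbf E_x|\tilde v(X_{T_{\mathcal K}})|\lesssim\delta+E\Xi+\sum_yh(y)\,E\,\mathbf E_x\Big[|G^<\nu_{\mathcal C(y)}(X_{T_y})-1|+G^<\nu^{(y)}(X_{T_y});T_y<\infty\Big].$$
The first part of the sum is $o(1)$ by Proposition 5(c). By (F2), the bound (26) holds for $\nu^{(y)}$ conditionally on $\tilde{\mathcal C}(y)$. So the second part is $O(\delta^2)$ by Proposition 5(d).

Insert these estimates in (25), let $R\to\infty$, and then let $\delta\to0$. ∎

By (23) and Lemma 6, $\partial_su_s=v+o(1)$ uniformly in $x$. Since $R^{-2}Gu_s$ is bounded, (24) becomes
$$\partial_su_s+R^{-2}G(u_s\,\partial_su_s)=R^{-2}G\psi_R+o(1).$$
All terms are bounded uniformly for $s\in[0,1]$. Integrating in $s$ by dominated convergence gives, uniformly in $x$,
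$$u_1+\tfrac12R^{-2}G(u_1^2)=R^{-2}G\psi_R+o(1).$$
So $u_1$ is within $o(1)$ of an $O(1/R)$-Lipschitz function, and $u_1\lesssim\zeta$. The functions $u_1(R\,\cdot)$ therefore have locally uniform subsequential limits. Each limit is a nonnegative solution of (1) that vanishes at infinity.

Such a solution is unique, because the difference of two of them is subharmonic wherever it is positive. Evaluating at the origin proves Theorem 1(1) for compactly supported $\psi$.

## 6. Proofs of Theorems 1 and 2

We must rule out long arms of negligible mass. Put
$$\theta^*(r)=E[|\varphi_0|;\mathcal C(0)\not\subset B_r].$$
The first half of the next proof is a Simon–Lieb type inequality; compare [CD2, RSZ, G].

**Lemma 7.** Let $F\subset\mathbb R^d$ be closed. Let $\Sigma$ be a sphere, disjoint from $F\cup\{0\}$, that separates $0$ from $F$. Let $\psi\in C_c^+$ be positive on $\Sigma$, and put $\beta=\frac12\operatorname{dist}(\Sigma,F)$. For $j\in\{0,1\}$,
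$$\lim_{s\to\infty}\limsup_{R\to\infty}\frac{E[|\varphi_0|^je^{-sZ_R(\psi)};0\leftrightarrow RF]}{\theta^*(\beta R)}=0.$$

*Proof.* Use the marks of Section 5. By (F2), the numerator is the mean of $E_D[|\varphi_0|^j;0\leftrightarrow RF]$.

For a vertex $y\in RF$, define
$$\Psi_y(\ell)=\frac{(2\ell_y)^{-1/2}}{|\mathcal C(y)\cap RF|},$$
where the cluster is that of $\{\ell>0\}$. This is a decreasing function of $\ell$. By (F3),
$$E_D[|\varphi_x|^j;x\leftrightarrow RF]=\sum_{y\in RF}\int\mu^D_{xy}(d\gamma)\,E_D\big[\omega_x^{1-j}\Psi_y(\ell+\ell^\gamma)\big].\tag{27}$$

Take $x=0$, and cut $\gamma$ at its first visit $\tau$ to a vertex within distance one of $R\Sigma$. Bound $\omega_0$ by $(2\xi)^{-1/2}$, where $\xi$ is the first holding time. Deleting the initial piece increases $\Psi_y$. By (27) with $j=1$, the remaining sum is then at most $\theta^*(\beta R)$. Since $\xi^{-1/2}\in L^{3/2}$, the ratio in the lemma is at most $C\Pi^{1/3}$, where
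$$\Pi=E\,\mathbf P_0(\tau<T_{\mathcal K}).$$

Before time $\tau$, the walk must travel a distance of order $R$ in a region where $\psi_R\ge c$. By the strong Markov property and Doob's inequality, for $\alpha>0$,
$$\mathbf P_0\Big(\tau<\infty,\ \sum_y\psi_R(y)L^y_\tau\le\alpha R^2\Big)\lesssim\alpha.$$
Markov's inequality, (23) and the concavity of $s\mapsto u_s$ now give
$$\Pi\lesssim\alpha+\frac{E[G_D\psi_R(0)]}{\alpha R^2}\le\alpha+\frac{u_s(0)}{\alpha s}.$$
By Section 5 and (2), $\limsup_Ru_s(0)\le\sqrt{2s\|\psi\|_\infty}$. Take $\alpha=s^{-1/4}$. ∎

**The arm upper bound.** By (F1),
$$E[|\varphi_0|^j(1-e^{-sZ_R(\psi)})]\lesssim sa_RR^{-2}.$$
Apply Lemma 7 with $F=\{|x|\ge1\}$ and $\Sigma=\{|x|=1/2\}$, and fix $s$ large. For all large $R$,
$$\theta(R)\vee\theta^*(R)\le Ca_RR^{-2}+\tfrac1{32}\theta^*(R/4).$$
Since $a_R$ is nondecreasing, iteration gives
$$\theta(R)\vee\theta^*(R)\lesssim a_RR^{-2}.\tag{28}$$

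**Convergence of the measure.** Write $\mathbb N^R=R^2a_R^{-1}P$. By (28),
$$\limsup_R\mathbb N^R(\mathcal C(0)\not\subset B_{MR})\lesssim M^{-2}.$$
Truncating $\psi$ outside $B_M$ therefore extends Theorem 1(1) to all bounded continuous $\psi\ge0$.

For any such $\psi_0$, consider the law of $Z_R$ under the finite measure $(1-e^{-Z_R(\psi_0)})\mathbb N^R$. Its Laplace functional at $\psi$ is
$$\mathbb N^R[1-e^{-Z_R(\psi+\psi_0)}]-\mathbb N^R[1-e^{-Z_R(\psi)}].$$
So this law converges weakly to the law of $Z$ under $(1-e^{-Z(\psi_0)})\mathbb N_0$.

**The volume.** Take $\psi_0=1$. Since the law of $Z(1)$ has no atoms, the law of $Z_R$ under $\mathbb N^R(\,\cdot\,;Z_R(1)\ge1)$ converges to that of $Z$ under $\mathbb N_0(\,\cdot\,;Z(1)\ge1)$. In particular,
$$P\big(|\mathcal C(0)|\ge\kappa R^4/a_R\big)\sim\sqrt{2/\pi}\;a_RR^{-2}.$$
Setting $n=\kappa R^4/a_R$ gives the volume asymptotics in Theorem 2.

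**The arm event.** Let $\mathcal A_R=\{\mathcal C(0)\not\subset B_R\}$. Choose $\psi_0$ with $\{\psi_0>0\}=B_1^c$. Then $1_{\mathcal A_R}\ge1-e^{-sZ_R(\psi_0)}$. Letting $R\to\infty$ and then $s\to\infty$ gives
$$\liminf_R\mathbb N^R(\mathcal A_R)\ge w_d(0).$$
Conversely, apply Lemma 7 with $F=\{|x|\ge1\}$, $\Sigma=\{|x|=1-\varepsilon\}$, and $\psi$ vanishing on $B_{1-2\varepsilon}$. By (28) and (2),
$$\limsup_R\mathbb N^R(\mathcal A_R)\le\mathbb N_0\big(Z(B_{1-2\varepsilon}^c)>0\big)=(1-2\varepsilon)^{-2}w_d(0).$$
This proves Theorem 2.

It also shows that $1_{\mathcal A_R}\mathbb N^R$ and $(1-e^{-sZ_R(\psi_0)})\mathbb N^R$ are close in total variation as $R\to\infty$ and then $s\to\infty$. Hence $Z_R$ converges under the arm conditioning as well.

**Hausdorff convergence.** Under either conditioning, $\mathcal C(0)/R$ is tight by (28). Let $(Z,\Gamma)$ be a subsequential limit. Then $\Gamma$ is connected and contains $\operatorname{supp}Z\ne\emptyset$.

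Take $c\in\mathbb Q^d$ and a rational $r$ with $0<r<|c|/3$. Apply Lemma 7 with $F=B(c,r)$, $\Sigma=\partial B(c,2r)$, and $\psi$ supported in $B(c,3r)$. The function
$$e^{-sZ(\psi)}\,1\{\Gamma\text{ meets the interior of }F\}$$
is lower semicontinuous. By Lemma 7 and (28), its mean tends to zero as $s\to\infty$.

So, almost surely, $Z(B(c,3r))>0$ whenever $\Gamma$ meets the interior of $B(c,r)$. Hence $\Gamma\setminus\{0\}\subset\operatorname{supp}Z$. Since $\Gamma$ is connected and $\operatorname{supp}Z$ is closed, the two sets are equal. This proves Theorem 1. ∎

## 7. Proof of Theorem 3

Let $d=6$. Call a loop *large* if it lies in $B_R$ and has diameter at least $\varepsilon R$. Every odd loop is large. We first show that, with probability tending to one, no cluster of $\mathcal L$ contains two large loops.

For $F\subset B(x,r)$, the measure of the random walk loops that meet $F$ and leave $B(x,10r)$ is $O(r^{-4}\operatorname{cap}F)$ [CS, Lemma 2.7]. Cover $B_{R+2}$ by $O_\varepsilon(1)$ small balls. It follows that the large loops whose skeleton comes within distance one of $\mathcal C\cap B_{R+1}$ have measure $O_\varepsilon(R^{-4}\operatorname{cap}(\mathcal C\cap B_{R+1}))$.

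If two large loops become connected when added to $\mathcal L$, both have this property for a common cluster $\mathcal C$ of $\mathcal L$. By the Mecke formula, the expected number of connected pairs of large loops is therefore at most
$$C_\varepsilon R^{-8}\,E\sum_{\mathcal C}\operatorname{cap}(\mathcal C\cap B_{R+1})^2.\tag{29}$$
For fixed $s$,
$$\operatorname{cap}(\mathcal C\cap B_{R+1})\le\sum_{z\in\mathcal C\cap B_{R+1}}\big(\mathrm{Es}_s(z)+1_{|z|>R-s}\big).$$
By (9), the limsup of (29) is $O_\varepsilon(\epsilon(s)^2+s^{-3})$. By (19), this tends to zero as $s\to\infty$.

We now use Werner's switching property [W2], in the form recalled in [LW, §§2 and 4.1]. Given the clusters, each cluster with an odd cycle contains an odd number of odd loops with probability $1/2$, independently of the others. Let $N_R'$ count the clusters for which this happens. Then $N_R'$ is Binomial$(M_R,1/2)$ given $M_R$. Also $N_R'\le N_R$, with equality with probability tending to one.

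In particular $EM_R\le2\lambda_R$, so $M_R$ is tight. Along a subsequence where $\lambda_R\to\lambda$ and $M_R\to M$ in law,
$$E\Big[\Big(\frac{1+t}2\Big)^M\Big]=e^{-\lambda(1-t)},\qquad t\in[0,1].$$
Hence $M$ is Poisson$(2\lambda)$. Fair thinning splits it into two independent Poisson$(\lambda)$ variables, which proves the theorem. ∎
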